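\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\ga}{\mathfrak{g}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}

\begin{document}
\title{The optimal range of monotonicity for $p$-capacitary potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fogagnolo, Mazzieri and Pinamonti attached a family of functions $V_q^p$ to the $p$-capacitary potential of a convex domain. We find all the exponents for which these functions are non-decreasing on every smooth bounded convex domain: apart from the constant case $q=1$, they are given by $q>1$ and $q(p-1)\geq1$. For every $p$ and in every dimension, this goes beyond the threshold dictated by the refined Kato inequality. For $p\geq 2$ the limiting case is a monotone entropy. We also show that convexity cannot be removed, and that the natural extension to $q<1$ is true in $\R^3$ and false in high dimension.
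\end{abstract}
\maketitle

\section{Introduction}
Let $n\geq3$ and $1<p<n$, and let $\Omega\subset\R^n$ be a smooth bounded domain with connected complement. Its $p$-\emph{capacitary potential} is the solution of
\begin{equation}\label{prob}
\dive(|Du|^{p-2}Du)=0\ \text{ in }\R^n\setminus\overline\Omega,\qquad u=1\ \text{ on }\partial\Omega,\qquad u\to0\ \text{ at infinity}.
\end{equation}
Let $C_p(\Omega)$ be the $p$-capacity, normalized to be $1$ on the unit ball. For $q\geq0$ and $t\in(0,1]$ set
\[
V_q^p(t)=\left(\frac{C_p(\Omega)}{t^{p-1}}\right)^{\frac{(n-1)(q-1)}{n-p}}\int_{\{u=t\}}|Du|^{q(p-1)}\,d\sigma .
\]
This function is constant if $q=1$ or if $\Omega$ is a ball. The main theorem of Fogagnolo, Mazzieri and Pinamonti \cite[Theorem 1.1]{FMP} says that it is non-decreasing if $\Omega$ is convex and $(p,q)$ belongs to
\[
\Lambda=\Big\{(p,q)\ \Big|\ 1<p<n,\quad q\geq1+\frac{n-p}{(p-1)(n-1)}\Big\}.
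\]
We prove that the exact range is the larger set
\[
\Lambda^*=\big\{(p,q)\ \big|\ 1<p<n,\quad q>1,\quad q(p-1)\geq1\big\},
\]
in which the condition on $q$ does not involve the dimension. For harmonic potentials, $q\geq2-1/(n-1)$ is replaced by $q>1$.

To describe what happens at $q=1$, put
\begin{equation}\label{Phi}
\Phi=\Big(\frac{p-1}{n-p}\Big)^{p-1}\frac{|Du|^{p-1}}{|\Sf^{n-1}|\,C_p(\Omega)},\qquad
\mathsf a(t)=|\Sf^{n-1}|\left(\frac{C_p(\Omega)}{t^{p-1}}\right)^{\frac{n-1}{n-p}}.
\end{equation}
Then $\Phi$ is a probability density on each level set, and $V_q^p$ is a constant multiple of $\mathsf a^{q-1}\int\Phi^q\,d\sigma$. The derivative of the last expression with respect to $q$ at $q=1$ is the entropy
\[
\mathcal E^p(t)=\int_{\{u=t\}}\Phi\log\big(\mathsf a(t)\Phi\big)\,d\sigma .
\]

\begin{theorem}\label{main}
Let $\Omega$ be a smooth bounded convex domain, and let $V$ be one of the following functions:
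\begin{enumerate}
\item[(i)] $V_q^p$, with $(p,q)\in\Lambda^*$;
\item[(ii)] $\mathcal E^p$, with $2\leq p<n$;
\item[(iii)] $-V_q^p$, with $n=3$ and $1/(p-1)\leq q<1$.
\end{enumerate}
Then $V'\geq0$ on $(0,1]$, and $V$ is a convex function of $1/t$. If $V'(t)=0$ for some $t\in(0,1]$, then $\Omega$ is a ball.
\end{theorem}

\begin{theorem}\label{sharp}
Let $1<p<n$, $q\geq0$ and $q\neq1$.
\begin{enumerate}
\item[(i)] If $q(p-1)<1$, there are convex domains, arbitrarily $C^\infty$-close to a ball, for which $(q-1)(V_q^p)'(1)<0$.
\item[(ii)] If $q<1$, there are ellipsoids for which $V_q^p(1)<V_q^p(0^+)$.
\end{enumerate}
Consequently, $V_q^p$ is non-decreasing for every smooth bounded convex domain if and only if $(p,q)\in\Lambda^*$.
\end{theorem}

Two further extensions suggest themselves, and both are false. The first is to remove convexity, which is known to be possible in $\Lambda$.

\begin{theorem}\label{nonconvex}
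Let $(p,q)\in\Lambda^*$, and suppose that
\[
q(p-1)-1<\begin{cases}\dfrac{(n-2)(p-1)}{n+p-2}&\text{if }p\geq2,\\[8pt] \dfrac{(n-2)(p-1)}{2(n-1)}&\text{if }p<2.\end{cases}
\]
Then $(V_q^p)'(1)<0$ for some smooth bounded domain with connected complement.
\end{theorem}

Such exponents $q$ exist whenever $(p-1)^2<n-1$. For $p=2$ they fill the interval $1<q<2-2/n$.

The second extension is to drop the condition $q>1$. If $p\leq2$ or $n=3$, Theorems \ref{main} and \ref{sharp} show that, for $q\neq1$, the function $(q-1)V_q^p$ is non-decreasing on all convex domains exactly when $q(p-1)\geq1$. This does not persist in general.

\begin{theorem}\label{high}
There is $q_0\in(0,1)$ with the following property. If $0<q<q_0$, if $n$ is a sufficiently large multiple of $4$, and if $p=n-1$, then $q(p-1)>1$, and there is a smooth bounded convex domain in $\R^n$ for which $(q-1)(V_q^p)'(t)<0$ at some $t$.
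\end{theorem}

For $p=2$, formulas of this kind go back to Colding \cite{Col} and Colding--Minicozzi \cite{CM} for Green's functions, and to Agostiniani--Mazzieri \cite{AM} for exterior domains. After \cite{FMP}, Agostiniani, Fogagnolo and Mazzieri \cite{AFM} obtained $(V_q^p)'(1)\geq0$ and $V_q^p(0^+)\leq V_q^p(1)$ without convexity, for the exponent needed in the Minkowski inequality. Benatti, Fogagnolo and Mazzieri \cite{BFM} proved full monotonicity across critical levels on manifolds with nonnegative Ricci curvature. See Benatti--Pluda--Pozzetta \cite{BPP} and Wang \cite{Wang} for later developments. In all these works the exponents lie in $\Lambda$, the range in which the integrand coming from the Bochner formula is pointwise nonnegative. We are not aware of an earlier monotonicity theorem for $V^p_q$ throughout $\Lambda^*\setminus\Lambda$, even for $p=2$.

Outside $\Lambda$ that integrand is indefinite. We bound its integral from below by a second level set integral, and we differentiate once more. The Codazzi equation eliminates the highest order terms, and the convexity of the level sets gives a sign to the others. The closest precedent for this step is the work of Zhou \cite{Zhou2} on integrals quadratic in the curvature of convex equipotential surfaces, for $n=3$ and $p=2$. A monotone entropy for equipotential curves in the plane appears in \cite{Zhou1}. A different monotone quantity for convex domains, involving the minimum of a weighted Gauss curvature, was recently found by Jin \cite{Jin}.

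We do not determine the exact range for non-convex domains. Nor do we classify the triples $(n,p,q)$ with $n\geq4$ and $q<1$ for which $V_q^p$ is non-increasing on all convex domains.

Section \ref{s2} collects the background and the consequences of Theorem \ref{main}. Section \ref{s3} reformulates the problem along the level set flow, and Section \ref{s4} proves the reformulated statement. Sections \ref{s5}, \ref{s6} and \ref{s7} contain the proofs of Theorems \ref{sharp}, \ref{nonconvex} and \ref{high}, and are independent of one another.

\section{Preliminaries and consequences of the main results}\label{s2}
\subsection{Preliminaries}
\begin{notation}
Throughout the paper,
\[
m=n-1,\quad \kappa=\frac1{p-1},\quad \lambda=\frac{n-p}{p-1}=m\kappa-1,\quad \alpha=q(p-1)-1,\quad \delta=q-1=\kappa(\alpha+2-p).
\]
We write $h$ and $H=\tr h$ for the shape operator and the mean curvature of a level set with respect to $\nu=-Du/|Du|$.
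\end{notation}

By the boundary estimates of \cite{Lie}, Hopf's lemma and Schauder theory, $u$ is smooth up to the boundary near $\partial\Omega$, with $Du\neq0$ there. The next statement combines the theorem of Lewis \cite{Lew} with \cite[Lemma 2.15]{CNSXYZ}; see also \cite[Section 2.1]{FMP}.

\begin{theorem}\label{lewis}
If $\Omega$ is convex, then $u$ is analytic and has no critical points in $\R^n\setminus\overline\Omega$, and its level sets are convex hypersurfaces on which $\int\Phi\,d\sigma=1$. Moreover $|x|^\lambda u(x)\to c_0:=C_p(\Omega)^\kappa$ as $|x|\to\infty$.
\end{theorem}

We shall use the following standard fact. Suppose that $p$-harmonic functions $u_j$ converge uniformly on an open set to a function $u_\infty$ without critical points. By the $C^{1,\beta}$ estimates \cite{DiB} the gradients converge locally uniformly, so the equations are locally uniformly elliptic and the convergence is smooth. Schauder estimates for the linear equation solved by the difference then give, on compact subsets and for large $j$,
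\begin{equation}\label{schauder}
\|u_j-u_\infty\|_{C^k}\leq C_k\sup|u_j-u_\infty| .
\end{equation}
By \cite{Lie} the same argument applies up to uniformly smooth boundaries, with the norm of the boundary values of $u_j-u_\infty$ added on the right.

\begin{lemma}\label{asym}
If $\Omega$ is convex, then $D^k(u-c_0|x|^{-\lambda})=O(|x|^{-\lambda-1-k})$ for all $k\geq0$.
\end{lemma}
\begin{proof}
Let $\Omega\subset B_R$, and extend $u$ by $1$, so that it is $p$-superharmonic in $\R^n$. If $|x|\geq|y|+2R$, the open half-space of points closer to $x$ than to $y$ does not meet $B_R$. Comparing $u$ with its reflection there gives $u(x)\leq u(y)$. Every sphere $\{|y|=r\}$ with $r>R$ contains a point where $u=c_0r^{-\lambda}$, since otherwise comparison with another multiple of $|y|^{-\lambda}$ would contradict Theorem \ref{lewis}. Hence
\[
c_0(|x|+2R)^{-\lambda}\leq u(x)\leq c_0(|x|-2R)^{-\lambda}\qquad\text{for }|x|>3R .
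\]
Now apply \eqref{schauder} to $r^\lambda u(r\,\cdot)$ as $r\to\infty$.
\end{proof}

In particular $\mathsf a(t)\Phi\to1$ uniformly on $\{u=t\}$ as $t\to0^+$. Thus
\begin{equation}\label{limits}
V_q^p(0^+)=C_p(\Omega)^q\lambda^{q(p-1)}|\Sf^{n-1}|,\qquad
\frac{V_q^p(t)}{V_q^p(0^+)}=\mathsf a(t)^{q-1}\!\int_{\{u=t\}}\!\Phi^q\,d\sigma,\qquad \mathcal E^p(0^+)=0 .
\end{equation}

\subsection{Consequences of Theorem \ref{main}}
Here $\Omega$ is smooth, bounded and convex.

\subsubsection{Local consequences}
By \eqref{first} below, $V'(1)\geq0$ is the first inequality of the next statement, with $r=q(p-1)$. The second follows by H\"older's inequality.

\begin{corollary}
Let $r\geq\max\{1,p-1\}$, or let $n=3$ and $r\geq1$. Then
\[
\int_{\partial\Omega}|Du|^r\,d\sigma\leq\frac{\lambda}{n-1}\int_{\partial\Omega}|Du|^{r-1}H\,d\sigma,\qquad
\|Du\|_{L^r(\partial\Omega)}\leq\frac{\lambda}{n-1}\|H\|_{L^r(\partial\Omega)} .
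\]
Equality in either holds only for balls.
\end{corollary}

The range in \cite{FMP} is $r\geq p-1+\frac{n-p}{n-1}$. For $p=2$, the corollary fills the gap between this range and Szeg\H o's bound for the capacity by the total mean curvature \cite{PS,FS}, which is the case $r=1$.

\subsubsection{Global consequences}
From $V(1)\geq V(0^+)$ and \eqref{limits} we obtain the following.

\begin{corollary}
If $2\leq p<n$, then
\[
-\int_{\partial\Omega}\Phi\log\Phi\,d\sigma\leq\log\Big(|\Sf^{n-1}|\,C_p(\Omega)^{\frac{n-1}{n-p}}\Big).
\]
If $1<p<2$, then $\lambda|\Sf^{n-1}|\,C_p(\Omega)^{\frac{n-2}{n-p}}\leq\int_{\partial\Omega}|Du|\,d\sigma$. Equality in either holds only for balls.
\end{corollary}

Thus, among smooth convex conductors of given capacity, the ball is the only one whose equilibrium distribution has maximal entropy.

\section{The level set flow}\label{s3}
\subsection{The geometry of the level sets}
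Let $\Omega$ be convex, and set
\[
w=-\lambda^{-1}\log u,\qquad \Sigma_s=\{w=s\},\qquad \phi=1/|Dw| ,
\]
so that $t=e^{-\lambda s}$ and $\Sigma_s$ moves with velocity $\phi\nu$. We write $\partial_s$ for the derivative along this normal flow, and $\nabla$, $\dive$, $\Delta$ for the operators of $\Sigma_s$. Define
\[
B=\phi h,\qquad S=B-I,\qquad W=\tr S=\phi H-m,\qquad v=\nabla\phi,\qquad d\mu=\mathsf a^{q-1}\Phi^q\,d\sigma .
\]
Convexity of the level sets means that $B\geq0$. By Lemma \ref{asym},
\begin{equation}\label{decay}
|S|+|v|=O(e^{-s}),\qquad \mu(\Sigma_s)\to1\qquad\text{as }s\to\infty .
\end{equation}
On each level set $d\mu$ is a constant multiple of $\phi^{-1-\alpha}d\sigma$. Hence every tangent field $Y$ satisfies
\begin{equation}\label{parts}
\int_{\Sigma_s}\phi\dive Y\,d\mu=\alpha\int_{\Sigma_s}\la Y,v\ra\,d\mu .
\end{equation}

\begin{lemma}\label{evol}
Along the flow, $\partial_s\phi=\phi(1+\kappa W)$, $\partial_s\log(\mathsf a\Phi)=-W$ and $\partial_s\,d\mu=-\delta W\,d\mu$. Moreover,
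\begin{align*}
\partial_sS&=-\phi\nabla^2\phi+B(\kappa WI-S),\\
\partial_s|v|^2&=2\kappa\phi\la v,\nabla W\ra+2\kappa W|v|^2-2\la Sv,v\ra .
\end{align*}
\end{lemma}
\begin{proof}
For any normal flow, $\partial_sg_{ij}=2\phi h_{ij}$, $\partial_s\,d\sigma=\phi H\,d\sigma$ and $\partial_sh=-\nabla^2\phi-\phi h^2$. Equation \eqref{prob} says that $\Phi\,d\sigma$ is invariant, so $\partial_s\log\Phi=-W-m$. Since $\Phi$ is proportional to $(e^{-\lambda s}/\phi)^{p-1}$ and $\mathsf a$ to $e^{ms}$, the first three identities follow. Next,
\[
\partial_sS=(1+\kappa W)B-\phi\nabla^2\phi-B^2,\qquad
\partial_s|v|^2=-2\la Bv,v\ra+2\la v,\nabla(\phi(1+\kappa W))\ra,
\]
which are the other two.
\end{proof}

\subsection{A reformulation of the main theorem}
Let
\[
A(s)=\mu(\Sigma_s)=\frac{V_q^p(e^{-\lambda s})}{V_q^p(0^+)},\qquad G(s)=\int_{\Sigma_s}W\,d\mu .
\]
By Lemma \ref{evol}, with a constant $c>0$,
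\begin{equation}\label{first}
A'=-\delta G,\qquad \frac{d}{ds}\mathcal E^p(e^{-\lambda s})=-G\big|_{q=1},\qquad
G(0)=c\int_{\partial\Omega}|Du|^\alpha\Big(H-\frac m\lambda|Du|\Big)d\sigma .
\end{equation}
For $s$ close to $0$ these formulas do not require convexity. The trace of the equation for $S$ is $\partial_sW=-\phi\Delta\phi+\lambda W+\kappa W^2-|S|^2$. By \eqref{parts} we get $G'=\lambda G-Q$, where
\[
Q(s)=\int_{\Sigma_s}\Big[|S|^2-W^2+\alpha\big(\kappa W^2+|v|^2\big)\Big]d\mu .
\]
In view of \eqref{decay},
\begin{equation}\label{GQ}
e^{-\lambda s_0}G(s_0)=\int_{s_0}^\infty e^{-\lambda s}Q(s)\,ds .
\end{equation}
This is the integral identity of \cite{FMP} in the present variables. The new point is the sign of $Q$.

\begin{theorem}\label{Qpos}
Let $\Omega$ be convex. Assume that $\alpha\geq\max\{0,p-2\}$, or that $n=3$ and $\alpha\geq0$. Then $Q\geq0$ on $[0,\infty)$. If $Q$ vanishes somewhere, then some level set of $u$ is a round sphere.
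\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{Qpos}]
Theorem \ref{Qpos} applies in all three cases, with $q=1$ in (ii). By \eqref{first}, the derivative of $V$ with respect to $1/t=e^{\lambda s}$ is a negative constant times $e^{-\lambda s}G(s)$. By \eqref{GQ}, the latter function is nonnegative and non-increasing. This proves monotonicity and convexity.

If $V'$ vanishes somewhere, then so does $Q$, and a level set is a sphere, with centre $x_0$ say. By uniqueness $u=c_0|x-x_0|^{-\lambda}$ outside this sphere, and by analyticity the same formula holds throughout $\R^n\setminus\overline\Omega$. Thus $\Omega$ is a ball.
\end{proof}

\section{Proof of Theorem \ref{Qpos}}\label{s4}
For a parameter $\theta\in[0,\alpha]$ put
\[
\tau=1-\theta\kappa,\qquad N=|S|^2-\tau W^2,\qquad J(s)=\int_{\Sigma_s}\big(N-\theta|v|^2\big)d\mu .
\]
Then
\begin{equation}\label{QJ}
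Q-J=\int_{\Sigma_s}\big[(\alpha-\theta)\kappa W^2+(\alpha+\theta)|v|^2\big]d\mu\geq0 .
\end{equation}
The term $|v|^2$ enters $J$ and $Q$ with opposite signs. This choice makes the second derivatives of $\phi$ disappear from $J'$.

\begin{proposition}\label{key}
Let $\varepsilon=2(\kappa-\tau)-\delta=\kappa(2\theta-\alpha-p+2)$. Then
\begin{equation}\label{Jder}
J'=-\int_{\Sigma_s}\Big[Z+(\delta+\varepsilon)(m\tau-1)W^2-\varepsilon WN+\la\mathcal Mv,v\ra\Big]d\mu ,
\end{equation}
where $Z=2\tr\big[B(S-\tau WI)^2\big]$ and
\[
\mathcal M=2(1-\alpha+\theta)\big((\tr B)I-B\big)+\big[\theta\delta\tr B+2(m-1)(\alpha-\theta)-m\theta\delta\big]I .
\]
\end{proposition}
\begin{proof}
Let $T=WI-S=\phi(HI-h)-(m-1)I$. We have $\partial_sN=2\la S-\tau WI,\partial_sS\ra$ and $S-\tau WI=-T+\theta\kappa WI$. Lemma \ref{evol} therefore gives $J'=\int(X_1+X_2)\,d\mu$, with
\begin{align*}
X_1&=2\phi\la T,\nabla^2\phi\ra-2\theta\kappa\phi\dive(Wv)+2\theta\la Sv,v\ra+\theta(\delta-2\kappa)W|v|^2,\\
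X_2&=2\tr\big[B(S-\tau WI)(\kappa WI-S)\big]-\delta WN .
\end{align*}
By the Codazzi equation $HI-h$ is divergence free, so $\phi\dive T=Tv+(m-1)v$. Hence \eqref{parts}, with $Y=Tv$, yields
\[
\int\phi\la T,\nabla^2\phi\ra\,d\mu=\int\big[(\alpha-1)\la Tv,v\ra-(m-1)|v|^2\big]d\mu .
\]
Using \eqref{parts} again with $Y=Wv$, together with $\kappa(\alpha+1)=1+\delta$, we find
\[
\int X_1\,d\mu=-\int\Big[2(1-\alpha+\theta)\la Tv,v\ra+\big(2(m-1)+\theta\delta W\big)|v|^2\Big]d\mu .
\]
The bracket is $\la\mathcal Mv,v\ra$, because $T=(\tr B)I-B-(m-1)I$ and $W=\tr B-m$.

For $X_2$, write $\kappa WI-S=(\kappa-\tau)WI-(S-\tau WI)$, and note that $\tr[B(S-\tau WI)]=N-(m\tau-1)W$. Thus
\[
X_2=-Z+2(\kappa-\tau)W\big(N-(m\tau-1)W\big)-\delta WN .
\]
Since $2(\kappa-\tau)=\delta+\varepsilon$, this gives \eqref{Jder}.
\end{proof}

Convexity gives $Z\geq0$ and $(\tr B)I-B\geq0$. For $p<2$ we need one more consequence of it.

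\begin{lemma}\label{alg}
If $B\geq0$, then $2(m-1)W^2+(m-W)(|S|^2-W^2)\geq0$.
\end{lemma}
\begin{proof}
We have $W\geq-m$. From $|S|^2\geq W^2/m$ and $|B|^2\leq(\tr B)^2$ we get
\[
-\tfrac{m-1}mW^2\leq|S|^2-W^2\leq(m-1)(2W+m).
\]
If $W\leq m$, the first bound shows that the expression is at least $\frac{m-1}m(m+W)W^2$. If $W\geq m$, the second shows that it is at least $m(m-1)(W+m)$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{Qpos}]
Let $\alpha_0=(p-1)(m-1)/m$. The condition $\alpha\geq\alpha_0$ defines $\Lambda$. In that range the claim is immediate, as in \cite{FMP}, because the integrand of $Q$ equals
\[
\big|S-\tfrac WmI\big|^2+\kappa(\alpha-\alpha_0)W^2+\alpha|v|^2
\]
and a closed connected umbilical hypersurface is a sphere. For $\alpha<\alpha_0$ we shall find $\theta\in[0,\alpha]$, $c_1>-2$ and $c_2>0$ such that
\begin{equation}\label{ode}
J'\leq c_1J-c_2\int_{\Sigma_s}Z\,d\mu .
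\end{equation}

\emph{Case 1: $|p-2|\leq\alpha<\alpha_0$.} Take $\theta=(\alpha+p-2)/2\in[0,\alpha]$. Then $\varepsilon=0$, $\delta\geq0$ and $m\tau-1=m\kappa(\alpha_0-\theta)>0$. Since $2(\alpha-\theta)=(p-1)\delta$ and $\alpha<p$,
\[
\mathcal M=(p-\alpha)\big((\tr B)I-B\big)+\delta\big[\theta\tr B+m(\alpha_0-\theta)\big]I\geq0 .
\]
So \eqref{ode} holds with $c_1=0$ and $c_2=1$.

In the two remaining cases $0\leq\alpha<1$, and we take $\theta=0$. Then $\tau=1$, $J=\int N\,d\mu$, $\mathcal M\geq0$ and $\delta-\varepsilon=2\kappa\alpha\geq0$.

\emph{Case 2: $0\leq\alpha<2-p$.} Here $\varepsilon>0$, and Lemma \ref{alg} gives
\[
(\delta+\varepsilon)(m-1)W^2-\varepsilon WN\geq\varepsilon\big[2(m-1)W^2-WN\big]\geq-\varepsilon mN .
\]
So \eqref{ode} holds with $c_1=\varepsilon m$ and $c_2=1$.

\emph{Case 3: $n=3$ and $0\leq\alpha<p-2$.} For $m=2$, diagonalizing $S$ shows that $Z=2W^2+(2-W)N$. Therefore
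\[
Z+(\delta+\varepsilon)W^2-\varepsilon WN=(1+\varepsilon)Z+(\delta-\varepsilon)W^2-2\varepsilon N .
\]
Since $1+\varepsilon=\kappa(1-\alpha)>0$, \eqref{ode} holds with $c_1=2\varepsilon$ and $c_2=1+\varepsilon$.

By \eqref{decay} we have $J=O(e^{-2s})$, so $e^{-c_1s}J\to0$. Integrating \eqref{ode} and using \eqref{QJ},
\[
Q(s_0)\geq J(s_0)\geq c_2\int_{s_0}^\infty e^{-c_1(s-s_0)}\int_{\Sigma_s}Z\,d\mu\,ds\geq0 .
\]
If $Q(s_0)=0$, then $Z=0$ for all $s\geq s_0$. For large $s$ we have $B>0$, and hence $S=\tau WI$. Thus $\Sigma_s$ is umbilical, so it is a sphere.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{s5}
\subsection{Perturbations of the ball}
Let $\alpha<0$. By \eqref{first}, it suffices to make $G(0)$ negative. Let $Y$ be a non-constant spherical harmonic with $-\Delta Y=\ell Y$ and $\fint Y^2=1$. The domain bounded by $\{e^{\epsilon Y(\omega)}\omega\mid\omega\in\Sf^{n-1}\}$ is convex for small $\epsilon>0$.

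Comparison with balls gives $|w-\log|x||\leq C\epsilon$. By \eqref{schauder}, applied near the boundary and on rescaled annuli, the functions $\zeta_\epsilon=(\log|x|-w)/\epsilon$ satisfy $|D^k\zeta_\epsilon|\leq C_k|x|^{-k}$ uniformly in $\epsilon$. In particular, $|Q(s)|\leq C\epsilon^2$ uniformly in $s$.

In the coordinates $x=e^s\omega$, any limit $\zeta$ of $\zeta_\epsilon$ is a bounded solution of the linearized problem
\[
(p-1)\zeta_{ss}-(n-p)\zeta_s+\Delta_{\Sf^{n-1}}\zeta=0,\qquad \zeta(0,\cdot)=Y .
\]
Expanding in spherical harmonics, we find $\zeta=e^{-\gamma s}Y$, where $\gamma>0$ solves $(p-1)\gamma(\gamma+\lambda)=\ell$. To first order in $\epsilon$, the hypersurface $\Sigma_s$ is the radial graph $\log|x|=s+\epsilon\zeta$, and
\[
\phi=e^s\big(1+\epsilon(1-\gamma)\zeta\big),\qquad h=e^{-s}\big(I-\epsilon\zeta I-\epsilon\nabla^2\zeta\big),\qquad S=-\epsilon(\nabla^2\zeta+\gamma\zeta I).
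\]
To the same order, $W=\epsilon(\ell-m\gamma)\zeta=\epsilon(p-1)\gamma(\gamma-1)\zeta$. Recall that $\fint|\nabla^2Y|^2=\ell^2-(m-1)\ell$. Dividing by $\epsilon^2e^{-2\gamma s}$ and letting $\epsilon\to0$, the integrals of $|S|^2-W^2$ and of $\kappa W^2+|v|^2$ tend respectively to
\begin{align*}
(m-1)\big[(2\gamma-1)\ell-m\gamma^2\big]&=(m-1)(p-1)\gamma(\gamma-1)(\lambda+2\gamma),\\
(\gamma-1)^2\big[(p-1)\gamma^2+\ell\big]&=(p-1)\gamma(\gamma-1)^2(\lambda+2\gamma).
\end{align*}
Dominated convergence in \eqref{GQ} gives
\[
\lim_{\epsilon\to0}\epsilon^{-2}G(0)=(p-1)\gamma(\gamma-1)\big[n-2+\alpha(\gamma-1)\big].
\]
This is negative when the degree of $Y$ is large, which proves (i).

\subsection{Long ellipsoids}
Let $q<1$, and let $\Omega_L$ be the ellipsoid with semiaxes $1,\dots,1,L$, so that $|\partial\Omega_L|\leq CL$ for $L\geq 1$. Fix $1<r<\min\{p,2\}$. The Sobolev inequality on the slices $\{x_n=\text{const}\}$ gives $C_r(\Omega_L)\geq cL$.

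If $f$ is a test function for $C_p(\Omega_L)$ and $\vartheta=\frac{p(n-r)}{r(n-p)}$, then the H\"older and Sobolev inequalities give $\|D|f|^\vartheta\|_r\leq C\|Df\|_p^\vartheta$. Hence
\[
C_p(\Omega_L)^{\frac1{n-p}}\geq c\,C_r(\Omega_L)^{\frac1{n-r}}\geq c\,L^{\frac1{n-r}} .
\]
By \eqref{limits} and H\"older's inequality,
\[
\frac{V_q^p(1)}{V_q^p(0^+)}\leq\Big(\frac{|\partial\Omega_L|}{\mathsf a(1)}\Big)^{1-q}\leq\Big(CL^{1-\frac{n-1}{n-r}}\Big)^{1-q}\longrightarrow0\qquad\text{as }L\to\infty .
\]
This proves (ii). The last assertion of the theorem follows from (i), (ii) and Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{nonconvex}}\label{s6}
The example is a ball with a cavity, reached through a small opening. Let $k=(n+p-2)/(p-1)$ and $\beta_0=1$ if $p\geq2$, and let $k=2$ and $\beta_0=1+2\lambda$ if $p<2$. The hypothesis allows us to fix $\beta>\beta_0$ so that $\gamma=\beta(k-1)$ satisfies
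\begin{equation}\label{expo}
0\leq\alpha(1+\gamma)<n-2 .
\end{equation}
We need a homogeneous barrier, of the kind used to estimate $p$-harmonic measure in \cite{LMTW}.

\begin{lemma}\label{barrier}
Write $y=x_n/|x|$. For small $\epsilon>0$, the function $\Psi=(y-\epsilon)^\beta|x|^{-\gamma}$ is $p$-subharmonic in the cone $\{y>\epsilon\}$.
\end{lemma}
\begin{proof}
Let $\psi_\epsilon=(y-\epsilon)|x|^{1-k}$ and $\mathcal N\psi=|D\psi|^{2-p}\dive(|D\psi|^{p-2}D\psi)$. On the unit sphere, $|D\psi_0|^2=1+k(k-2)y^2$ and
\[
\mathcal N\psi_0=ky\Big[(p-1)k-(n+p-2)+\frac{(p-2)(k-2)(1-y^2)}{1+k(k-2)y^2}\Big].
\]
For $y\geq0$ this is nonnegative if $p\geq2$, and it equals $-2(n-p)y$ if $p<2$. In both cases
\[
\psi_\epsilon\,\mathcal N\psi_\epsilon+(\beta-1)(p-1)|D\psi_\epsilon|^2>0
\]
on the closed upper hemisphere for $\epsilon=0$, and hence for small $\epsilon$. By homogeneity, $\Psi=\psi_\epsilon^\beta$ is $p$-subharmonic where $\psi_\epsilon>0$.
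\end{proof}

Fix $x_0\in\partial B_1$. For small $\rho>0$, let $\mathcal B$ be the ball of radius $1/2$ centred at $(1/2-\rho)x_0$. Remove $\overline{\mathcal B}$ from $B_1$, drill a channel of radius $\rho$ through the thin wall at $x_0$, and round off its two edges at scale $\rho$ by removing more material. We obtain a smooth domain $\Omega\subset B_1\setminus\overline{\mathcal B}$, which coincides with $B_1\setminus\overline{\mathcal B}$ outside $U=B_{3\rho}(x_0)$. The set $\partial\Omega\cap U$ has area at most $C\rho^{n-1}$, and it has interior and exterior tangent balls of radius $c\rho$. All constants are independent of $\rho$.

By \eqref{first}, we must show that $\int_{\partial\Omega}|Du|^\alpha(H-m|Du|/\lambda)\,d\sigma<0$. Let $f=1-u$, extended by zero to a $p$-subharmonic function on $\R^n$, and let $f_0=1-|x|^{-\lambda}$.

\emph{The outer sphere.} By comparison, $f\geq f_0$ outside $B_1$. Hence $|Du|\geq\lambda$ on $\partial B_1\setminus U$. Since $H=m$ there, this part of the integral is nonpositive.

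\emph{The opening.} Let $M=\max_{\partial B_1}f$, which is attained in $\overline U$. By comparison, $f\leq M$ in $B_1$ and $f\leq f_0+M$ outside. So $f\leq M':=M+C\rho$ in $B_{20\rho}(x_0)$. The nonnegative supersolution $M'-f$ equals $M'$ on a fixed proportion of $U$. The weak Harnack inequality \cite{Tru} gives $M'-f\geq cM'$ on $U$, so that $C\rho\geq cM'$. Radial barriers now give $|Du|\leq C$ on $\partial\Omega\cap U$. Since $|H|\leq C/\rho$ and $\alpha\geq0$, this part of the integral is at most $C\rho^{n-2}$.

\emph{The cavity.} Choose new coordinates, centred at $(1-\rho)x_0$, in which $\mathcal B=\{|x|^2<x_n\}$. Then $\mathcal B$ contains $\mathcal C=\{y>\epsilon,\ \rho<|x|<\epsilon\}$. We know that $f\geq f_0\geq c\rho$ at distance $\rho$ outside the unit ball. A Harnack chain of bounded length through the channel then gives $f\geq c\rho$ on $\{|x|=\rho,\ y\geq\epsilon\}$. By Lemma \ref{barrier} and comparison,
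\[
f\geq c\rho^{1+\gamma}\Big(\Psi-\max_{|x|=\epsilon,\ y\geq\epsilon}\Psi\Big)\qquad\text{in }\mathcal C .
\]
Thus $f(\epsilon e_n/2)\geq c\rho^{1+\gamma}$. By Harnack's inequality, a bound of the same form holds on the ball of radius $1/4$ concentric with $\mathcal B$. A radial barrier gives $|Du|\geq c\rho^{1+\gamma}$ on $\partial\mathcal B\setminus U$, where $H=-2m$.

The whole integral is therefore at most $C\rho^{n-2}-c\rho^{\alpha(1+\gamma)}$. By \eqref{expo}, this is negative for small $\rho$.\qed

\section{Proof of Theorem \ref{high}}\label{s7}
Let $K$ be a positive diagonal $2\times2$ matrix, and let $\ga$ be the centred Gaussian measure on $\R^2$ with covariance $K^{-1}$. Write $\dive_\ga Y=\dive Y-\la Kz,Y\ra$. Our domains are modelled on solutions of
\begin{equation}\label{mfg}
F_s+\tfrac12|\nabla F|^2=\log\rho,\qquad \rho_s+\dive_\ga(\rho\nabla F)=0\qquad\text{on }\R^2\times[0,\infty).
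\end{equation}
The role of $A(s)$ is played by $\int\rho^q\,d\ga$. System \eqref{mfg} is a first-order mean field game; see \cite{GS} for integrals of $\rho^q$ along such systems, and \cite{Gue} for the Gaussian ansatz under a logarithmic coupling. We first find a solution with $F$ convex for which $\int\rho^q\,d\ga$ initially decreases. We then transfer it to $\R^n$ by convex duality. In this section $\partial_s$ is an ordinary partial derivative.

\subsection{A Gaussian solution}
\begin{lemma}\label{matrix}
Let $\eta=1/100$, $\Gamma=\diag(1,\eta)$ and $K=\Gamma^2$. The system
\begin{equation}\label{ER}
\dot E=K-R-E^2,\qquad \dot R=-ER-RE
\end{equation}
has a solution on $[0,\infty)$ such that $E$ and $R$ are symmetric and positive definite, $(E,R)\to(0,K)$ exponentially, and the quadratic form $\xi\mapsto\la R(E+\Gamma)\xi,\xi\ra$ is indefinite at $s=0$.
\end{lemma}
\begin{proof}
The equilibrium $(0,K)$ is hyperbolic, with stable subspace $(R-K)_{ij}=\sqrt{K_{ii}+K_{jj}}\,E_{ij}$. Its local stable manifold is a smooth graph over $E$, invariant under a change of sign of the off-diagonal entries. For diagonal matrices the system decouples.

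Start at the point of this manifold where $E_{11}=a_0$, $E_{22}=b_0$ and $E_{12}=f_0$, with $0<f_0\ll b_0\ll a_0\ll1$. There $R_{12}=(\sqrt{1+\eta^2}+o(1))f_0$, and the eigenvalues of $R$ are $r_1>1$ and $r_2>\eta^2$, close to $1$ and $\eta^2$. We follow the solution \emph{backwards}, and a prime denotes the backward derivative.

Let $(\cos\vartheta,\sin\vartheta)$, $(-\sin\vartheta,\cos\vartheta)$ be the eigenframe of $R$. In this frame let $a,b$ be the diagonal entries of $E$, and let $f$ be the off-diagonal one. Put $g=\sin\vartheta\cos\vartheta$ and $\varrho=(r_1+r_2)/(r_1-r_2)$. Then \eqref{ER} becomes
\begin{gather*}
r_1'=2ar_1,\qquad r_2'=2br_2,\qquad \vartheta'=\varrho f,\qquad f'=2\frac{br_1-ar_2}{r_1-r_2}f+(1-\eta^2)g,\\
a'=a^2+r_1-1+(1-\eta^2)\sin^2\vartheta+(1+2\varrho)f^2,\\
b'=b^2+r_2-\eta^2-(1-\eta^2)\sin^2\vartheta+(1-2\varrho)f^2 .
\end{gather*}
Consider the maximal interval on which
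\begin{equation}\label{boot}
b_0/2<b<1,\qquad r_2<2\eta^2,\qquad |f|+|\vartheta|<\sqrt{f_0}.
\end{equation}
There $a$ and $r_1$ increase, $\varrho\leq1+5\eta^2$, and $a^2\leq a'\leq a^2+r_1$. So the interval has length at most $2/a_0$. Moreover $(a^2/r_1)'\leq(\log r_1)'$, whence
\begin{equation}\label{ar}
a^2\leq r_1(1+\log r_1)\leq r_1^2 .
\end{equation}
The equations for $f$ and $\vartheta$ thus have bounded coefficients, and $|f|+|\vartheta|\leq C(a_0)f_0$. As $f_0\to0$, the pair $(b,r_2)$ approaches uniformly a solution of $b'=b^2+r_2-\eta^2$, $r_2'=2br_2$. This solution is increasing and stays within $C(a_0)b_0$ of $(0,\eta^2)$. Hence \eqref{boot} persists until the solution blows up. At that time $a\to\infty$, and by \eqref{ar} also $r_1/a\to\infty$.

Initially $g>0$, and $f/g$ is close to $(1-\eta^2)/\sqrt{1+\eta^2}$, so $f>(1-\eta/2)g$. While this inequality holds, $g$ increases. At a first time of equality, \eqref{boot} and \eqref{ar} would give
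\[
\big(f-(1-\tfrac\eta2)g\big)'\geq\big[1-6\eta^2-(1-\tfrac\eta2)^2(1+5\eta^2)\big]g>0,
\]
which is impossible. Therefore the off-diagonal entry $f-(1-\eta)g$ of $E+\Gamma$ stays above a positive constant.

The symmetric part of $R(E+\Gamma)$ then has off-diagonal entry at least $cr_1$, while the product of its diagonal entries is $O(r_1a)$. It is thus indefinite close to the blow-up time, where also $E>0$. We call one such time $s=0$, and return to forward time.

The matrices $R(s)$ are congruent to each other, hence positive definite. Let $\ell(s)$ be the least eigenvalue of $E(s)$, with unit eigenvector $x$. Differentiating \eqref{ER} gives
\[
\la\ddot Ex,x\ra=2\ell\,\la(R-\dot E)x,x\ra .
\]
At a negative minimum of $\ell$ we would have $\la\dot Ex,x\ra=0$ and $\la\ddot Ex,x\ra\geq0$, a contradiction. So $\ell\geq0$. The same identity gives $\ddot\ell\leq C\ell$ in the viscosity sense, and $\ell>0$ by the strong maximum principle.
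\end{proof}

Let $\xi(s)=e^{-s\Gamma}\xi_0$, and let $\rho\,\ga$ be the Gaussian measure with mean $\xi$ and covariance $R^{-1}$. Let $F$ be a quadratic polynomial in $z$ with $\nabla F=E(z-\xi)+\dot\xi$. By \eqref{ER}, the second equation of \eqref{mfg} holds, and
\[
\nabla\big(F_s+\tfrac12|\nabla F|^2\big)=Kz-R(z-\xi)=\nabla\log\rho .
\]
We choose the constant term of $F$ so that the first equation holds and all the coefficients of $F$ decay exponentially. We have
\[
\frac d{ds}\int\log\rho\,d\ga=\la R(E+\Gamma)\xi,\xi\ra+\text{terms independent of }\xi_0 .
\]
Fix $\xi_0$ so that this is negative at $s=0$. Then $\frac d{ds}\int\rho^qd\ga=q\int\rho^q\partial_s\log\rho\,d\ga$ is negative at $s=0$ for all $q$ in some interval $(0,q_0)\subset(0,1)$. Fix such a $q$. There are disjoint compact intervals $I_1,I_2\subset(0,1)$, with $I_1$ to the left of $I_2$, such that
\begin{equation}\label{viol}
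\fint_{I_1}\int\rho^q\,d\ga\,ds>\fint_{I_2}\int\rho^q\,d\ga\,ds .
\end{equation}

Let $L$ be a large multiple of $100$. From now on we replace $F$, $\rho$, $K$, $I_j$ by
\[
L^{-1}F(Lz,Ls),\qquad \rho(Lz,Ls),\qquad L^2K,\qquad L^{-1}I_j .
\]
This preserves \eqref{mfg} and both sides of \eqref{viol}. Now $K=\diag(k_1,k_2)$ with integers $k_i\geq2$. With $C$ independent of $L$,
\begin{equation}\label{small}
F(\cdot,0)\geq-C/L,\qquad \int|F(\cdot,0)|\,d\ga\leq C/L .
\end{equation}

\begin{lemma}\label{trunc}
There are smooth functions $\tilde F$ and $\tilde\rho>0$ on $\R^2\times[-s_0,\infty)$, for some $s_0>0$, which solve the second equation of \eqref{mfg} and have the following properties.
\begin{enumerate}
\item[(i)] $\nabla\tilde F=0$ and $\tilde\rho=1$ for large $|z|$, while $\tilde F=0$ and $\tilde\rho=1$ for large $s$.
\item[(ii)] $\tilde F$ satisfies \eqref{small}, and $\nabla^2\tilde F(\cdot,0)\geq-\frac12I$.
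\item[(iii)] $\int|\tilde\rho-\rho|\,d\ga<L^{-2}$ for $0\leq s\leq1$. Moreover, with $\tilde h=\tilde F_s+\frac12|\nabla\tilde F|^2$,
\[
\int_0^\infty\!\!\int\big[e^{\tilde h}-\tilde\rho-\tilde\rho(\tilde h-\log\tilde\rho)\big]d\ga\,ds<L^{-2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The solution extends to slightly negative times with $E>0$. Let $\psi(s)$ decrease from $1$ to $0$ on $[T,T+1]$, with $|\psi'|\leq2$. Choose a smooth $\beta$ with $\beta(y)=y$ for $y\leq M$, constant for $y\geq M^2$, and such that $0\leq\beta'\leq1$ and $|y\beta''(y)|\leq C/\log M$. Put $\tilde F=\psi\,\beta(F)$, and let $\tilde\rho$ solve the continuity equation with $\tilde\rho=1$ for $s\geq T+1$.

Since $F$ is a uniformly convex quadratic polynomial for $s\leq T+1$, property (i) holds, and $\nabla^2\beta(F)=\beta'\nabla^2F+O(1/\log M)$. So (ii) holds for large $M$.

For (iii), first replace $\beta$ by the identity. Then $\tilde\rho\,\ga$ is Gaussian, and its mean and covariance are within $O(e^{-cT})$ of those of $\rho\,\ga$, uniformly in $s$. The quadratic polynomial $\tilde h-\log\tilde\rho$ has coefficients $O(e^{-cT})$ and vanishes for $s\geq T+1$. Hence (iii) holds for a large $T$, which we fix.

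It remains to check that the integrals converge as $M\to\infty$. On compact sets, $\tilde F$ and $\tilde\rho$ are eventually independent of $M$. The fields $\nabla\tilde F$ are uniformly Lipschitz. So the measures $\tilde\rho\,\ga$ have uniformly bounded moments, and $|\tilde h|+|\log\tilde\rho|\leq C(1+|z|^2)$. Finally, $0\leq\psi\beta'\leq1$ gives $e^{\tilde h}\leq(1+\rho)e^{|\psi'F|}$, which is integrable on $\R^2\times[0,T+1]$ when $T$ is large. The tails of the integrals are therefore uniformly small.
\end{proof}

\subsection{Construction of the domains}
Let $n=4d$ and $p=n-1$, so that $\lambda=1/(n-2)$. Let $d\omega$ be the uniform probability measure on $\Sf^{n-1}$. The symbols $o$ and $O$ refer to $n\to\infty$ with $L$ fixed, and Hessians are measured in the operator norm. Write $\sqrt n\,\omega=(\zeta^1,\zeta^2)\in\mathbb C^d\times\mathbb C^d$, and define
\[
z_i=\frac{c_i}{\sqrt d}\operatorname{Re}\sum_{j=1}^d(\zeta^i_j)^{k_i},\qquad
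g_i=|D_\zeta z_i|^2=\frac{c_i^2k_i^2}d\sum_{j=1}^d|\zeta^i_j|^{2k_i-2},\qquad c_i^{-2}=2^{k_i-1}k_i\,k_i! .
\]
Represent $\omega$ as a normalized Gaussian vector. The central limit theorem shows that the law of $z=(z_1,z_2)$ tends to $\ga$, and that $g_i-1=O(n^{-1/2})$ in probability. The $z_i$ are spherical harmonics, and on $\Sf^{n-1}$
\[
\Delta z_i=-k_i(n+k_i-2)z_i,\qquad \la\nabla z_i,\nabla z_j\ra=ng_i\delta_{ij}-k_ik_jz_iz_j .
\]
Where $g_i\leq2$ we have $|\zeta^i_j|\leq Cd^{1/(2k_i-2)}$. So $D^2_\zeta z_i$, $D_\zeta g_i$ and $D^2_\zeta g_i$ are bounded there by a constant times a negative power of $n$.

Let $\chi=\prod_i\chi_0((g_i-1)\log n)$, where $\chi_0\in C_c^\infty(\R;[0,1])$ equals $1$ near $0$. Then $\chi=1$ outside a set of measure $o(1)$, and $|\nabla\chi|^2+|\nabla^2\chi|=o(n)$. On the support of $\chi$, uniformly for bounded $z$,
\begin{equation}\label{almost}
\la\nabla z_i,\nabla z_j\ra=n\delta_{ij}+o(n),\qquad \nabla^2z_i=o(n).
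\end{equation}

In the coordinates $x=e^s\omega$, put $\tilde w=s+\chi\tilde F(z,s)/n$. The set $\{\tilde w=0\}$ is a smooth radial graph $s=\varphi(\omega)$, with $\varphi=O(1/n)$. Let $\Omega$ be the domain that it bounds. Implicit differentiation, \eqref{almost} and Lemma \ref{trunc}(ii) give
\[
-\nabla^2\varphi=\frac\chi n\sum_{i,j}\tilde F_{ij}(z,0)\,dz_i\otimes dz_j+o(1)\geq-\big(\tfrac12+o(1)\big)I .
\]
The second fundamental form of $\partial\Omega$ is a positive multiple of $I+d\varphi\otimes d\varphi-\nabla^2\varphi$. Hence $\Omega$ is convex for large $n$. Let $u=e^{-\lambda w}$ be its potential. Comparison with balls shows that $\Theta=n(w-s)$ lies between the minimum and the maximum of its boundary values, which are $\chi\tilde F(z,0)+o(1)$.

\subsection{Conclusion of the proof}
From now on $\nabla$ is the gradient of the product cylinder $\R\times\Sf^{n-1}$, and integrals are taken over $\{s>\varphi\}$ with respect to $ds\,d\omega$. The $p$-energy of a function $U$ is a constant multiple of $\int e^s|\nabla U|^p$. Define
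\[
Y=\frac{\chi\tilde\rho(z,s)}n\sum_i\tilde F_i(z,s)\nabla z_i,\qquad \rho_n=1+\int_s^\infty\dive_{\Sf^{n-1}}Y\,ds',\qquad X=e^{-s}(\rho_n\partial_s+Y).
\]
Then $e^sX$ is divergence free. By \eqref{almost}, the formula for $\Delta z_i$ and the continuity equation, $\rho_n=1+\chi(\tilde\rho-1)+o(1)$ uniformly. In particular $\rho_n$ lies between two positive constants. With $p'=p/(p-1)$, put
\begin{equation}\label{young}
\mathcal G(U)=e^s\big[|\nabla U|^p+(p-1)|X|^{p'}-p\la X,\nabla U\ra\big]\geq e^s\big(|\nabla U|^{p/2}-|X|^{p'/2}\big)^2 .
\end{equation}
The inequality follows from $2\sqrt{xy}+(p-2)y\geq p\,x^{1/p}y^{1/p'}$.

Let $U=(1-e^{-\lambda w})/\lambda$ and $\tilde U=(1-e^{-\lambda\tilde w})/\lambda$. These functions agree on $\partial\Omega$ and at infinity, so $\int e^s\la X,\nabla(U-\tilde U)\ra=0$. Since $U$ minimizes the energy,
\[
\int\mathcal G(U)\leq\int\mathcal G(\tilde U).
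\]
The function $\mathcal G(\tilde U)$ vanishes for $s\geq T+1$. For $s\leq T+1$ we have, uniformly,
\[
e^s|\nabla\tilde U|^p=\exp\Big(\chi\tilde F_s+\tfrac12\chi^2\sum_i\tilde F_i^2\Big)+o(1),\qquad e^s|X|^{p'}=\rho_n+o(1).
\]
The angle between $X$ and $\nabla\tilde U$ is $O(n^{-1/2})$ everywhere, and it is $o(n^{-1/2})$ where $\chi=1$. Also $x+(p-1)y-px^{1/p}y^{1/p'}\to x-y-y\log(x/y)$, locally uniformly for $x,y>0$. Thus $\mathcal G(\tilde U)$ is uniformly bounded, and where $\chi=1$ it differs by $o(1)$ from the integrand in Lemma \ref{trunc}(iii).

Since $w-s=O(1/n)$, we have $e^s|\nabla U|^p=(1+o(1))|\nabla w|^p$ for $s\leq1$. So \eqref{young} gives, for large $n$,
\begin{equation}\label{close}
\int_{\{s\leq1\}}\big(|\nabla w|^{p/2}-\rho_n^{1/2}\big)^2\leq2L^{-2}.
\end{equation}

In what follows $C$ is independent of $L$, and $n$ is large depending on $L$. Since $\rho_n$ has mean $1$ on each sphere, \eqref{close} gives $\int_{\{s\leq1/L\}}|\nabla w|^p\leq C/L$. Moreover $\partial_s\Theta\leq n(|\nabla w|-1)\leq2|\nabla w|^p$. We integrate this along rays from $\partial\Omega$, and use \eqref{small} for the boundary values. Together with \eqref{close} and the lower bound for $\Theta$ found above, this yields
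\begin{equation}\label{final}
\Theta\geq-\frac CL,\qquad \fint_{I_j\times\Sf^{n-1}}|\Theta|\leq\frac CL,\qquad \fint_{I_j\times\Sf^{n-1}}\big||\nabla w|^p-\tilde\rho(z,s)\big|\leq\frac C{\sqrt L}.
\end{equation}

By the coarea formula, there is a constant $c(\Omega)>0$, independent of $j$, such that
\[
c(\Omega)\fint_{I_j}A(s)\,ds=\frac1{|I_j|}\int_{\{w\in I_j\}}e^{-(n-2-\alpha)\Theta/n}\,|\nabla w|^{\alpha+2}.
\]
Here $(n-2-\alpha)/n\to1-q$ and $(\alpha+2)/p\to q<1$, so the integrands are uniformly integrable. The set $\{w\in I_j\}$ differs from $I_j\times\Sf^{n-1}$ by measure $O(1/n)$. By \eqref{final}, the convergence of the law of $z$, and Lemma \ref{trunc}(iii),
\[
\lim_{L\to\infty}\ \limsup_{n\to\infty}\ \Big|c(\Omega)\fint_{I_j}A\,ds-\fint_{I_j}\int\rho^q\,d\ga\,ds\Big|=0,\qquad j=1,2 .
\]
The two sides of \eqref{viol} do not depend on $L$. Hence, for a large fixed $L$ and all large $n$, the mean of $A$ over $I_1$ exceeds its mean over $I_2$. So $A'<0$ somewhere, that is, $(V_q^p)'(t)>0$ for some $t$. Since $q<1$, the proof is complete.\qed

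\end{document}
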